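# The maximin share gap is $(\log n)^{-1+o(1)}$

Claude

*Autonomous unpublished manuscript*

## 1. Results

Hsu's dissertation proves that maximin share (MMS) allocations exist in several settings with $n$ agents and at most $n+5$ items. With more items they can fail to exist. We determine by how much they can fail, up to a factor of $(\log\log n)^2$, for both goods and chores.

All preferences are additive. For goods, let $\mu_i(d)$ be the maximum, over partitions of the items into $d$ bundles, of agent $i$'s least bundle value. Her MMS is $\mu_i(n)$. For chores, her MMS is the minimum, over partitions into $n$ bundles, of her largest bundle cost.

The *gap for goods* is the least $\gamma$ such that every $n$-agent instance has an allocation giving each agent at least $1-\gamma$ times her MMS. The *gap for chores* is the least $\gamma$ such that all chores can always be allocated at cost at most $1+\gamma$ times each agent's MMS.

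### Previous results

These are the best results I know. They are cited from memory, and no proof below depends on them.

- **Goods.** Kurokawa, Procaccia and Wang proved non-existence and a $2/3$ guarantee. Later guarantees include $3/4$ (Ghodsi et al.), $3/4+3/3836$ (Akrami–Garg), $10/13$ (Heidari–Kaviani–Seddighin–Shahrezaei) and $7/9$ (Huang–Zhou, 2025).
- **Chores.** The best guarantee is $13/11$ (Huang and Segal-Halevi, 2023).
- **Lower bounds.** Feige, Sapir and Tauber (2021) proved a gap of at least $1/n^4$ for goods, and asked whether the gap tends to zero. I recall a 2026 preprint of Ezra and Garbuz proving $\Omega(1/\log^2 n)$ for goods and chores.
- **Ordinal guarantees.** Following Budish (2011), one asks for the least $d$ such that everyone can receive $\mu_i(d)$. The best general bound is $4\lceil n/3\rceil$ (Akrami–Garg–Sharma–Taki).

### New results

**Theorem 1.** There are absolute constants $c,C>0$ such that, for all sufficiently large $n$, the gaps for goods and for chores both lie between
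$$\frac{c}{\log n}\qquad\text{and}\qquad \frac{C(\log\log n)^2}{\log n}.$$

Thus the optimal MMS ratio tends to $1$, with no restriction on the number of items or their values. This answers the question of Feige, Sapir and Tauber.

**Theorem 2.** Put $\kappa(d)=\lceil170\log_2^2d\rceil$. If $2\le n\le d-\kappa(d)$, every goods instance with $n$ agents has an allocation giving each agent at least $\mu_i(d)$.

Hence $d=n+O(\log^2n)$ suffices. Also, in any $n$-agent instance, any prescribed set of $n-\kappa(n)$ agents can receive their full MMS.

**Corollary 3.** For every fixed $\eta>0$ there is a polynomial-time algorithm, for any number of agents, with the following guarantee. If a goods instance admits an $\alpha$-MMS allocation with $\alpha\le1$, the algorithm finds an $(\alpha-\eta)$-MMS allocation.

### Method

We first round a fractional allocation, leaving only polylogarithmically many agents unserved. This adapts Karmarkar and Karp's rounding for bin packing. We then construct a partition in which every bundle is acceptable to many agents, and use it to serve the remaining agents.

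The last step follows the absorption philosophy of Rödl, Ruciński and Szemerédi, and uses the Steinitz lemma as Eisenbrand and Weismantel do in integer programming. The lower bound uses the perturbed rigid partitions of Kurokawa–Procaccia–Wang and Feige–Sapir–Tauber, with an encoding whose weights are only $O(\log n)$.

## 2. Preliminaries

Logarithms have base $2$ unless indicated. Write $[t]=\{1,\dots,t\}$. Intervals are sets of integers. Partitions are indexed and may have empty parts.

An instance on items $[m]$ is *ordered* if $v_i(1)\ge\dots\ge v_i(m)$ for all $i$, where values may have either sign. It suffices to treat ordered instances (Bouveret and Lemaître). Indeed, sort each agent's values and allocate the sorted instance. At time $s$, let the owner of sorted item $s$ choose her favourite remaining real item. It is at least as good as her $s$-th best.

A *request* is a multiset $Q$ of items. Let $Q[t]$ count its elements in $[t]$. Summation by parts gives
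$$v(Q)=\sum_{t<m}\bigl(v(t)-v(t+1)\bigr)Q[t]+v(m)Q[m].\tag{1}$$
This also holds for fractional multiplicities.

**Lemma 4.** In an ordered instance, suppose $\sum_iQ_i[t]\le t$ for all $t$. Then there are disjoint bundles $X_i$ with $|X_i|=|Q_i|$ and $v_i(X_i)\ge v_i(Q_i)$.

*Proof.* List all requested copies as $j_1\le j_2\le\cdots$. The hypothesis gives $s\le j_s$. Give item $s$ to the owner of the $s$-th copy. ∎

**Lemma 5.** The following choices can be made so that the bounds hold for every nonincreasing $w\ge0$.

(a) Given $z\in[0,1]^m$, there is a random set $S$ with $\Pr(j\in S)=z_j$ such that, in every outcome,
$$\Bigl|w(S)-\sum_jz_jw(j)\Bigr|\le\max_{j:z_j>0}w(j).$$

(b) Given an interval $J$ and shares $\varphi_i\ge0$ summing to $1$, there is a partition $(Y_i)$ of $J$ with $|w(Y_i)-\varphi_iw(J)|\le\max_{j\in J}w(j)$.

*Proof.* For (a), take $\theta$ uniform in $[0,1)$ and define $S$ by $|S\cap[t]|=\lfloor z_1+\dots+z_t+\theta\rfloor$.

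For (b), use Tijdeman's chairman assignment theorem (*Discrete Mathematics*, 1980). It gives, by a greedy algorithm, a partition in which the number of elements of $Y_i$ among the first $s$ items is within $1$ of $\varphi_is$, for all $i,s$.

In both cases, apply (1) on the support of $z$ or on $J$. Its coefficients are nonnegative and sum to the largest value there. ∎

Call a goods instance *$d$-normal* if it is ordered and each agent $i$ has a partition $P_i$ into $d$ bundles of value exactly $1$.

To guarantee $\theta\mu_i(d)$ in general, it suffices to guarantee $\theta$ in $d$-normal instances. For each agent with positive share, take an optimal partition and divide each item's value by the value of its bundle. The new values are at most $v_i/\mu_i(d)$. An agent with zero share can copy the valuation of an agent with positive share, and if there is none, there is nothing to prove. Finally, sort.

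## 3. A rounding lemma

Suppose each of $n\ge2$ agents has her own finite set of *options*. The options have weights $x_o\ge0$, summing to at most $1$ for each agent. For a function $f$ on options, put $f(x)=\sum_ox_of(o)$. A *chain* is a finite sequence $f_1\le f_2\le\cdots$ of functions from options to $\{0,\dots,M\}$, where $M\ge1$.

**Lemma 6.** Given $p\ge1$ chains and one further real function $g\ge0$, we can select at most one option per agent so that:

1. for $f=g$ and for each $f$ in a chain, the sum of $f$ over the selected options is at most $f(x)$;
2. at most $n-\sum_ox_o+21p\ell\log n$ agents have no selected option, where $\ell=\lceil\log(nM)\rceil$.

We call agents without a selected option *unserved*.

*Proof.* Give each agent a null option, on which all functions vanish, carrying her missing weight. An agent is *active* if at least two of her options have positive weight.

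While the number $N$ of active agents is at least $12p\ell$, perform the following round, changing only their weights. Put $\delta=8p\ell/N\le1$. Let $F(f)$ be the active agents' contribution to $f(x)$ at the start of the round.

In each chain, group the functions with $F(f)\ge1$ by the value of $\lfloor\log_{1+\delta}F(f)\rfloor$. Call the last function of each group its *checkpoint*. Since $F(f)\le nM$ and $\ln(1+\delta)\ge\delta/2$, there are at most $p(1+2\ell/\delta)=p+N/4$ checkpoints. Now take three steps.

1. In each chain, take the last $f$ with $F(f)<1$, if there is one. Move the weight of all active options with $f>0$ to the null options. By integrality, this moves weight less than $1$ per chain.
2. Divide all active non-null weights by $1+\delta$, moving the excess to the null options. This moves weight at most $\delta N=8p\ell$.
3. Consider nonnegative weights on the current support that preserve each agent's total, all checkpoint values, the value of $g$, and the total null weight. Move to a vertex of this polytope.

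Step 3 has $N$ agent equations and at most $p+N/4+2\le N/2$ other equations. A vertex therefore has at most $3N/2$ positive coordinates, so at most $N/2$ agents remain active.

No function increases during the round. This is clear for $g$. A chain function with $F(f)<1$ now has contribution zero. Any other chain function $f$, with checkpoint $f'$, now has contribution at most $F(f')/(1+\delta)\le F(f)$.

There are at most $\log n$ rounds, each adding at most $9p\ell$ null weight. Finally, give the fewer than $12p\ell$ remaining active agents their null options. ∎

## 4. Proof of Theorem 2

**Lemma 7.** Consider a $d$-normal instance with $2\le n\le d$ agents, and let $\theta\le1$. Suppose each agent $i$ has a random bundle $B_i$ such that:

- $v_i(B_i)\ge\theta$ in every outcome;
- $\sum_i\Pr(j\in B_i)\le1-\kappa(d)/d$ for every item $j$;
- for each $i$, $\Pr(j\in B_i)$ is the same for all $j>d^2$.

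Then some allocation gives every agent value at least $\theta$.

*Proof.* Put $h=\min(m,d^2)$ and $\kappa=\kappa(d)$. Apply Lemma 6 to the outcomes of the random bundles, weighted by their probabilities. Use the single chain $|B\cap[t]|$ for $t\le h$, and
$$g(i,B)=\frac{v_i(B\setminus[h])}{v_i((h,m])},$$
with $0/0=0$. The hypotheses give $g(x)\le1-\kappa/d$. At most $k\le84\log^2d$ agents are unserved.

A served agent with selected bundle $B$ requests $B\cap[h]$. She also requests later items so that exactly $\lceil g(i,B)s\rceil$ of them lie in $(h,h+s]$, for each $s\le m-h$. By (1), her request is worth at least $v_i(B)\ge\theta$.

An unserved agent requests the set $U$ of multiples of $q=\lceil d/2\rceil$ in $[m]$. Each item is worth at most $1$, so
$$q\,v_i(U)\ge\sum_{j\ge q}v_i(j)\ge d-q+1\ge q.$$
Thus $v_i(U)\ge1$. Also $U[t]\le2t/d$.

The ceilings add at most $n$ requests to a prefix $[t]$. They do so only when $t>d^2$, in which case $n\le t/d$. So the number of requests in $[t]$ is at most
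$$(1-\kappa/d)t+(2k+1)t/d\le t.$$
Apply Lemma 4. ∎

For Theorem 2, let $B_i$ be uniform in $P_i$ and take $\theta=1$. Each item has total probability $n/d\le1-\kappa(d)/d$. ∎

## 5. A partition whose bundles are all popular

Given a partition of $[h]$ into intervals, called *zones*, the *profile* $\pi(Q)$ of a request is the vector counting its elements in each zone.

**Lemma 8.** Let $K,L\ge2$ be integers. Let $A$ be a nonempty set of agents with nonincreasing valuations $u_i:[h]\to\{\lambda_1>\dots>\lambda_K\}$. Suppose each has a partition $P_i$ of $[h]$ into $n$ parts of at most $L$ items. Put $\Lambda=48K^4L(1+\log h)$. Then there exist:

- a *leader* $a\in A$, with $P_a=(B_1,\dots,B_n)$;
- a partition of $[h]$ into $D\le2K$ zones;
- vectors $y_1,\dots,y_n\in\{0,\dots,L\}^D$ with sum $\pi([h])$;
- sets $T_1,\dots,T_n\subseteq A$, at most $K$ of them distinct, each of size at least $|A|/(4K\Lambda^K)$,

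such that $u_\tau(Q)\ge u_a(B_i)$ whenever $\tau\in T_i$ and $\pi(Q)=y_i$.

*Proof.* Let $t_{i,k}$ count the items that $i$ values at least $\lambda_k$, and put $t_{i,0}=0$. Her $k$-th *step* is $(t_{i,k-1},t_{i,k}]$.

The *signature* of a nonempty interval $(x,x']$ is $(s,\lfloor Lx'/2^s\rfloor)$, where $2^s\le x'-x<2^{s+1}$. If two intervals have the same signature, their right endpoints differ by less than $1/L$ times the length of either.

**Choosing similar agents.** Call $k$ *settled* in a set of agents if their $k$-th steps are all nonempty and have the same signature. Start with $T=A$. Whenever a subset of size at least $|T|/\Lambda$ settles an additional index, replace $T$ by that subset.

At the end, $|T|\ge|A|/\Lambda^K$. For each unsettled $k$, every signature occurs among the $k$-th steps of fewer than $|T|/\Lambda$ members of $T$.

**Choosing the leader.** Consider the multiset of endpoints $t_{\tau,k}$ with $\tau\in T$ and $0\le k\le K$. It has at most $2K|T|$ elements. Call $(x,x']$ *heavy* if $[x,x')$ contains at least $|T|/(4K^2)$ of them.

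Fix a point $t$ and a scale $s$. The intervals of that scale with $t\in[x,x')$ have $t<x'<t+2^{s+1}$, so they have at most $2L+1\le3L$ signatures. By double counting, the number of signatures of heavy intervals is at most
$$2K\cdot3L(1+\log h)\cdot4K^2=\Lambda/(2K).$$
Hence at most $|T|/2$ agents have a heavy step with an unsettled index.

For each $k$, fewer than $|T|/(2K)$ agents $a\in T$ violate
$$|\{\tau\in T:t_{\tau,k}\ge t_{a,k}\}|\ge|T|/(2K).\tag{2}$$
To see this, consider the violator with least $t_{a,k}$. We can therefore choose $a\in T$ who satisfies (2) for every $k\in[K]$ and has no heavy unsettled step.

**Blocks.** The first nonempty step of $a$ is heavy, since $t_{\tau,0}=0$ for all $\tau$. It is therefore settled. Merge each settled step of $a$ with the unsettled steps immediately following it. This partitions $[h]$ into at most $K$ *blocks*.

Consider a block $(x,x']$ beginning with settled step $k$. The leader values each of its items at most $\lambda_k$. Every agent in
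$$T^k=\{\tau\in T:t_{\tau,k}\ge x'\}$$
values each of its items at least $\lambda_k$. The unsettled steps in the block are not heavy, so at most $|T|/(4K)$ agents have $t_{a,k}\le t_{\tau,k}<x'$. By (2), $|T^k|\ge|T|/(4K)$.

Let $b=\min_{\tau\in T}t_{\tau,k}$. Since $k$ is settled and $T^k$ is nonempty,
$$0\le x'-b<(x'-x)/L.$$
Call the items of $(b,x']$ *doubtful*. Every other item of the block is worth at least $\lambda_k$ to all of $T$. Take the nonempty intervals $(x,b]$ and $(b,x']$, over all blocks, as the zones.

**Separating the doubtful items.** Join each doubtful item to every part of $P_a$ that meets its block. Any $s$ doubtful items lie in blocks of total size at least $Ls$, and these blocks meet at least $s$ parts. By Hall's theorem, the doubtful items can be matched to distinct parts.

We can therefore permute the items within each block so that each $B_i$ becomes a part $U_i$ with at most one doubtful item. Put $y_i=\pi(U_i)$. If $U_i$ has a doubtful item in the block beginning with step $k$, put $T_i=T^k$. Otherwise let $T_i$ be any of the sets $T^k$.

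Let $\tau\in T_i$ and $\pi(Q)=y_i$. Then $Q$ and $B_i$ have equally many elements in each block. Within a block, $\tau$ values each element of $Q$ at least as much as $a$ values any item. Thus $u_\tau(Q)\ge u_a(B_i)$. ∎

## 6. Serving every agent

**Proposition 9.** There is an absolute $c_0>0$ such that the following holds for all sufficiently large $n$. Let $K,L\ge2$ be integers and let $\rho\ge1$, with
$$K\log(KL\rho\log n)\le c_0\log n.\tag{3}$$
Let $n$ agents have nonincreasing valuations $u_i$ on $[h]$, taking values in a common set of $K$ numbers in $[-1,1]$. Each agent has a partition $P_i$ of $[h]$ into $n$ parts, some designated *regular*. Assume:

- every regular part has at most $L$ items;
- summed over all agents, there are at most $\rho n$ irregular parts, and their total size is at most $\rho n$;
- $A$ is a set of at least $\sqrt n$ agents, all of whose parts have at most $L$ items.

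Let $\psi(i,W)\ge0$ be any function on the regular parts. Then there are a partition $(X_i)$ of $[h]$, an agent $a\in A$, and disjoint sets of agents $R$ and $R'\subseteq A$ with $|R|=|R'|\le\sqrt n$, such that:

1. each $i\notin R\cup R'$ has $u_i(X_i)\ge u_i(W_i)$ for a regular part $W_i\in P_i$;
2. each $i\in R$ has $u_i(X_i)\ge u_i([h])/n-1/L$;
3. the agents $\tau\in R'$ have $u_\tau(X_\tau)\ge u_a(B^\tau)$ for distinct parts $B^\tau\in P_a$;
4. $\sum_{i\notin R\cup R'}\psi(i,W_i)\le\frac1n\sum_{i,W}\psi(i,W)$.

*Proof.* Note that $h\le Ln$. Apply Lemma 8 to $A$. Call the sets $T_i$, and the set of all agents, *groups*. There are at most $K+1$ groups.

**Rounding.** Apply Lemma 6 with weight $1/n$ on each regular part and $g=\psi$. Use these chains, at most $5K$ in total:

- for each zone $(x,x']$, the functions $|W\cap(x,t]|$ with $x<t\le x'$;
- for each group $G$, the functions $\mathbf 1_{i\in G}|W\cap[t]|$;
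- for each group $G$, the functions $\mathbf 1_{i\in G}(L-|W\cap[t]|)$, in decreasing order of $t$.

At most $k_0=\rho+105K\lceil\log(nL)\rceil\log n$ agents are unserved. Let $W_i$ be the selected part, or the empty set if $i$ is unserved. The zone chains give
$$\sum_i|W_i\cap(x,t]|\le t-x\qquad(x<t\le x').\tag{4}$$
With $e=\rho+Lk_0$, the other chains give
$$\frac{|G|t}{n}-e\le\sum_{i\in G}|W_i\cap[t]|\le\frac{|G|t}{n}.\tag{5}$$
For the lower bound, the fractional value in the third chain is at most $L|G|-|G|t/n+\rho$. Its selected value is at least $L(|G|-k_0)-\sum_{i\in G}|W_i\cap[t]|$.

Put $r=(k_0+e)(4KL+1)^{2K}$. Each of $r$, $e$ and $\Lambda^K$ is at most $(KL\rho\log n)^{O(K)}$. For small enough $c_0$, condition (3) therefore gives
$$r\le\sqrt n,\qquad |T_i|\ge3L^2(2r+e).\tag{6}$$

**Isolating the error.** We use the Steinitz lemma in the form of Grinberg and Sevast'yanov (1980): vectors in $\mathbb R^D$ of norm at most $L$ that sum to zero can be ordered so that every partial sum has norm at most $DL$. This holds for any norm.

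It follows that a minimal nonempty zero-sum family in $\{-L,\dots,L\}^D$ has at most $(2DL+1)^D$ members, since its nonempty partial sums must be distinct.

Consider the $n$ vectors $\pi(W_i)-y_i$. By (4), their sum is coordinatewise nonpositive. By (5) for the group of all agents, adding at most $e$ standard unit vectors makes the sum zero.

Partition this enlarged family into minimal zero-sum subfamilies. Mark each subfamily that contains an added unit vector or the vector of an unserved agent. Let $R$ be the set of agents in marked subfamilies. Then $|R|\le r$, and every agent outside $R$ is served. The unmarked subfamilies sum to zero, so
$$\sum_{i\notin R}\pi(W_i)+\sum_{i\in R}y_i=\pi([h]).\tag{7}$$

**Finding partners.** Fix $i\in R$ and put $\bar u_i=u_i([h])/n\in[-L,L]$. For $u_i$, the absolute values of the coefficients in (1) sum to at most $3$. Thus (5) gives
$$\sum_{\tau\in T_i}\bigl(u_i(W_\tau)-\bar u_i+1/L\bigr)\ge|T_i|/L-3e.$$
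Each summand is at most $3L$. By (6), at least $2r$ summands are nonnegative. We can therefore greedily choose distinct partners $\tau(i)\in T_i\setminus R$, for $i\in R$, with
$$u_i(W_{\tau(i)})\ge\bar u_i-1/L.$$
Let $R'$ be the set of partners.

**Final requests.** An agent $i\notin R\cup R'$ requests $W_i$. An agent $i\in R$ requests $W_{\tau(i)}$. Her partner $\tau(i)$ makes the request of profile $y_i$ that consists only of copies of the last items of zones.

By (7), the number of requests in each zone equals its size. A proper initial segment of a zone contains only requests from the sets $W_j$ with $j\notin R$, so (4) applies to it. Hence Lemma 4 applies and allocates all $h$ items.

Conclusions 1 and 2 hold by construction. Conclusion 3 follows from Lemma 8, with $B^{\tau(i)}=B_i$. Conclusion 4 follows from Lemma 6 and $\psi\ge0$. ∎

## 7. The upper bounds in Theorem 1

Let $n$ be large. Take an integer
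$$2\le L\le c_1\frac{\log n}{(\log\log n)^2}$$
with $c_1$ a small absolute constant, and put $\varepsilon=1/L$. We prove the guarantees $1-4\varepsilon$ for goods and $1+7\varepsilon$ for chores. Taking $L$ as large as allowed gives the theorem.

Both applications of Proposition 9 will have $K=O(L\log L)$, part-size parameter at most $2L^2$, and $\rho\le(\log n)^{O(1)}$. The left side of (3) is then $O(L(\log\log n)^2)$, so (3) holds.

### 7.1 Goods

Take an $n$-normal instance and write $\kappa=\kappa(n)$. An item is *large* for $i$ if she values it at least $\varepsilon$, and *small* otherwise. Her large items form a prefix $[b_i]$ with $b_i\le Ln\le n^2$.

Let $s_j$ be the fraction of agents for whom $j$ is small. Call $i$ *rich* if
$$\sum_js_jv_i(j)=\frac1n\sum_{i'}v_i((b_{i'},m])\ge4\kappa L.$$

**Case 1: at least $2\kappa$ agents are rich.** Choose a set $E$ of exactly $2\kappa$ rich agents. Each takes the random bundle of Lemma 5(a) with $z_j=\varepsilon s_j/(2\kappa)$. Its value is always at least $2-1=1$.

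Every other agent picks a uniform bundle of $P_i$. She then uses Lemma 5(a) to delete each of its small items with probability $\varepsilon$. The remaining value is always at least $1-2\varepsilon$.

The total probability of item $j$ is
$$\varepsilon s_j+\frac1n\sum_{i\notin E}(1-\varepsilon\mathbf 1_{j>b_i})
=1-\frac1n\sum_{i\in E}(1-\varepsilon\mathbf 1_{j>b_i})\le1-\frac\kappa n.$$
Items beyond $n^2$ are small for everyone, so each agent's probabilities are constant there. Lemma 7 finishes this case.

**Case 2: fewer than $2\kappa$ agents are rich.** Each agent has total value $n$, so
$$\sum_{i,i'}v_i((b_{i'},m])\le6\kappa Ln^2.$$
Define
$$\Phi(h)=\frac1n\sum_i\bigl(Lv_i((h,m])+|b_i-h|\bigr).$$
Since $\max(b_i-b_{i'},0)\le Lv_i((b_{i'},m])$, the average of $\Phi(b_{i'})$ over $i'$ is at most $18\kappa L^2$.

Put $\Delta=36\kappa L^2$. At least $n/2$ agents $i'$ have $\Phi(b_{i'})\le\Delta$. Their values $b_{i'}$ lie within $\Delta$ of the mean of all $b_i$, so they take at most $2\Delta+1$ values. Let $h$ be the most frequent of these. Then $\Phi(h)\le\Delta$, and $h\ge1$ because $\Phi(0)\ge Ln>\Delta$.

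Call $(h,m]$ the *tail* and put $S_i=v_i((h,m])$. The integer $\lfloor\log_{1+\varepsilon}(1+S_i)\rfloor$ takes $O(L\log n)$ values. So there is a set $A$ of at least $\sqrt n$ agents such that
$$b_\tau=h,\qquad S_\tau\ge(1-\varepsilon)S_a-\varepsilon\qquad\text{for all }a,\tau\in A.\tag{8}$$

For $j\le h$, set $u_i(j)=0$ if $v_i(j)<\varepsilon^2$. Otherwise round $v_i(j)$ down to a number $\varepsilon^2(1+\varepsilon)^s$ with integer $s\ge0$. This uses $K=O(L\log L)$ values.

Use the parts $B\cap[h]$ for $B\in P_i$. Call such a part regular if all its items are large for $i$ and $v_i(B\setminus[h])\le\varepsilon$. A regular part has at most $L$ items and rounded value at least $(1-\varepsilon)^2$.

Agent $i$ has at most $|b_i-h|+LS_i$ irregular parts, so there are at most $\Delta n$ in total. Each contains at most $L$ large items, and together they contain at most $\Delta n$ small items. For agents in $A$, all items in $[h]$ are large. Proposition 9 therefore applies with $\rho=(L+1)\Delta$ and $\psi=0$.

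Agents outside $R\cup R'$ already have value at least $1-2\varepsilon$. We assign tail shares to the others and realize them by Lemma 5(b).

- **If $i\in R$ and $S_i\le\varepsilon n$,** she needs no share. The items rounded to zero are worth at most $\varepsilon^2h\le\varepsilon n$ in total. Thus $u_i([h])\ge(1-3\varepsilon)n$, and she already has at least $1-4\varepsilon$.
- **If $i\in R$ and $S_i>\varepsilon n$,** give her share $2L/n$. It yields value at least $2-1=1$.
- **If $\tau\in R'$,** let $B\in P_a$ be the full bundle corresponding to $B^\tau$. She already has at least $(1-\varepsilon)v_a(B\cap[h])$. Give her share $(1-\varepsilon)v_a(B\setminus[h])/S_a$, with $0/0=0$. By (8), all tail items are small for her, and the share yields at least $(1-\varepsilon)^2v_a(B\setminus[h])-2\varepsilon$. Her total is at least $1-4\varepsilon$.

The bundles of $P_a$ used here are distinct, so the shares sum to at most $1-\varepsilon+2L/\sqrt n\le1$. Any unused share can be added arbitrarily. ∎

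### 7.2 Chores

An agent with MMS zero can take everything. Otherwise scale every MMS to $1$, and let $P_i$ be a partition into $n$ bundles of cost at most $1$.

Sort so that $c_i(1)\ge\dots\ge c_i(m)$, and add zero-cost chores so that $m>h:=Ln$. Each agent's total cost is at most $n$, so every chore in the tail $(h,m]$ costs at most $\varepsilon$.

For each agent, start from the parts $B\cap[h]$ with $B\in P_i$. Redistribute the chores of cost below $\varepsilon^2$ so that each part gets at most $L$ of them. Call the resulting parts $W_B$. They have size at most $L^2+L\le2L^2$.

Round $\max(c_i(j),\varepsilon^2)$ up to an integer power of $1+\varepsilon$, obtaining $\hat c_i(j)\le1$. There are $O(L\log L)$ possible values, and
$$\hat c_i(W_B)\le(1+\varepsilon)\bigl(c_i(B\cap[h])+\varepsilon\bigr)\le c_i(B\cap[h])+3\varepsilon.\tag{9}$$

We apply Proposition 9 to $u_i=-\hat c_i$, with the order of $[h]$ reversed and $2L^2$ in place of $L$. All parts are regular, $\rho=1$, and $A$ contains everyone. Whatever $\psi$ is, (9) shows that each agent pays at most $1+4\varepsilon$ for her chores in $[h]$.

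Put $S_i=c_i((h,m])\le n$. If some $S_i=0$, that agent takes the tail and we are done. Otherwise let $E$ consist of the $\lfloor\varepsilon n\rfloor$ agents with least $S_i$, and put $S^*=\max_{i\in E}S_i$. Define
$$\varphi(i,W_B)=\mathbf 1_{i\notin E}\,\frac{c_i(B\setminus[h])}{S_i},\qquad \psi=\frac1{S^*}-\varphi\ge0.$$
We have $\frac1n\sum_{i,W}\varphi(i,W)\ge1-\varepsilon$. Conclusion 4 therefore gives
$$\sum_{i\notin R\cup R'}\varphi(i,W_i)\ge1-\varepsilon-2\sqrt n/S^*.$$

Give each $i\notin R\cup R'$ the tail share $\varphi(i,W_i)$. Give every agent a further share $2\varepsilon/S_i$. The shares total at least $1$, because
$$\sum_i\frac\varepsilon{S_i}\ge\varepsilon\qquad\text{and}\qquad\sum_i\frac\varepsilon{S_i}\ge\frac{\varepsilon|E|}{S^*}\ge\frac{2\sqrt n}{S^*}.$$
Reduce the shares to total $1$ and apply Lemma 5(b).

An agent outside $R\cup R'$ with $W_i=W_B$ pays at most $c_i(B)+6\varepsilon$, by (9). Any other agent pays at most $1+4\varepsilon+3\varepsilon$. ∎

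## 8. The lower bounds in Theorem 1

We construct integer instances in which every MMS is $O(\log n)$ and no MMS allocation exists.

Let $n\ge64$. Choose $M=2^k$ with $32M\le n<64M$, and the largest integer $q$ with $(6q+2)M\le n$. Then $5\le q\le10$ and $n<(6q+8)M\le(8q-2)M$. Hence
$$4qM>\lceil n/2\rceil.\tag{10}$$

### Two partitions

Take a ladder graph with $H=k+3q=O(\log n)$ levels. Level $i$ has a left and a right node, joined by a rung numbered $3i$. For $i<H$, the left and right rail edges from level $i$ up to level $i+1$ are numbered $3i+1$ and $3i+2$.

Nodes on level $i$ have multiplicity $m_i=\min(2^{i-1},M)$. Put $a_i=m_{i+1}/m_i\in\{1,2\}$. A node on level $i$ has $a_i$ *slots* for its upward edge, one for its downward edge, and one for its rung. Missing edges have no slots.

The rail edges going up from level $i$ have *tag* $t_i$, equal to $2$ for odd $i$ and $3$ for even $i$. The rung on level $i$ has tag $a_it_i-t_{i-1}$, omitting the term of any missing edge. Each edge $j$ has two item types, $j^+$ and $j^-$, whose *signed tags* are plus and minus the tag of $j$.

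For a left node $v$, the pattern $P_v$ fills its upward slots with $+$ items and its other slots with $-$ items. For a right node, $P_v$ uses the opposite signs. Let $Q_v$ be $P_v$ with every sign reversed.

In both patterns the signed tags sum to zero, and these are the only such fillings of the slots. Indeed, the absolute tags at a node form one of
$$(2,2,4),\quad(2,2,3,1),\quad(3,3,2,4),\quad(2,3,1),\quad(2,2),\quad(3,3),$$
and each list has exactly one split into two sides of equal sum.

For each node $v$ on level $i$, create $m_i$ bundles, each consisting of $P_v$ and one extra item, a *key* of type $v$. This gives $(6q+2)M-2\le n$ bundles. Bring the number up to $n$ with filler keys whose patterns are empty. These bundles define the items and a partition $\mathcal P$.

The two endpoints of every edge use opposite signs and equally many items in total. Replacing every $P_v$ by $Q_v$ therefore gives a second partition $\mathcal Q$ of the same items.

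### Weights that force these partitions

Put $Z=10^9H$ and $\Theta=10Z$. An item of edge $j$ with signed tag $\sigma$ has weight
$$w=Z+10^6j+10^4\sigma+5^{\,j\bmod5}\in[0.99Z,\,1.01Z].$$
A key of type $v$ has weight $\Theta-w(P_v)=\Theta-w(Q_v)$, and a filler key has weight $\Theta$. Every key weighs more than $\Theta/2$.

**Lemma 10.** Up to exchanging identical items, $\mathcal P$ and $\mathcal Q$ are the only partitions into $n$ bundles of weight $\Theta$.

*Proof.* Each bundle contains exactly one key, and filler keys are alone.

Consider a bundle whose key has type $v$, on level $i$. Its other items have total weight $w(P_v)$. Since $|P_v|\le4$ and their weights are within $1\%$ of $Z$, there are exactly $|P_v|$ of them.

A sum of at most four signed tags has absolute value at most $16$. A sum of at most four of the powers of $5$ is at most $2500$, and has no carries in base $5$. So the items have the same sum of edge numbers as $P_v$, signed tags summing to zero, and the same multiset of edge numbers modulo $5$.

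Let $j_s$ be the edge numbers of the slots of $v$. The items' edge numbers can thus be written as $j_s+5z_s$, with integers $z_s$ summing to zero. Since $|j_s-3i|\le2$,
$$\sum_s(j_s+5z_s)^2-\sum_sj_s^2=\sum_s\bigl(25z_s^2+10(j_s-3i)z_s\bigr)\ge5\sum_sz_s^2.$$
Summed over all bundles, the left side is zero, because the partition uses the same items as $\mathcal P$. So every $z_s$ is zero, and each key of type $v$ is accompanied by $P_v$ or $Q_v$.

Let $\xi_v$ be the fraction of these keys accompanied by $P_v$. Counting the items of one sign on an edge $vv'$ gives $\xi_v+(1-\xi_{v'})=1$. The ladder is connected, so all $\xi_v$ are equal. Level $1$ has multiplicity $1$, so their common value is $0$ or $1$. ∎

### The agents

On each rail, split the top $3q$ nodes into consecutive triples. These nodes all have multiplicity $M$.

For the middle node $v$ of each triple, put $\delta_{\mathcal P}=2$ on its keys and $\delta_{\mathcal P}=-1$ on the two rail item types in $P_v$. Put $\delta_{\mathcal P}=0$ on all other items.

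Then $\delta_{\mathcal P}$ sums to zero on every bundle of $\mathcal P$. It sums to $-1$ on each of the $4qM$ bundles of $\mathcal Q$ belonging to outer nodes of triples. Define $\delta_{\mathcal Q}$ symmetrically.

Take $\lceil n/2\rceil$ agents with $\delta=\delta_{\mathcal P}$ and $\lfloor n/2\rfloor$ agents with $\delta=\delta_{\mathcal Q}$. For goods, use values $100w+\delta$. For chores, use costs $100w-\delta$. Each agent has a partition into $n$ bundles of equal value or cost, so every MMS equals $100\Theta$.

Suppose an MMS allocation exists.

- For goods, a bundle of weight at most $\Theta-1$ has at most ten items. Its value is then at most $100\Theta-80$. So every allocated bundle has weight at least $\Theta$.
- For chores, a bundle of cost at most $100\Theta$ has at most ten items. Its integer weight is then at most $\Theta+0.2$, hence at most $\Theta$.

The total weight is $n\Theta$, so in both cases every bundle has weight exactly $\Theta$. By Lemma 10 the partition is $\mathcal P$ or $\mathcal Q$. In either one, $4qM$ bundles are unacceptable to one type of agent. By (10), there are too few agents of the other type to take them, a contradiction.

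By integrality, every allocation misses some agent's MMS by at least $1$. Both gaps are therefore at least
$$\frac1{100\Theta}=\frac{10^{-12}}H=\Omega(1/\log n).$$
This completes the proof of Theorem 1. ∎

## 9. Proof of Corollary 3

We may assume that $\eta<1$ is rational. Woeginger's approximation scheme (*Operations Research Letters*, 1997) finds in polynomial time, for each agent, an $n$-partition whose worst bundle has value $\tilde\mu_i\ge(1-\eta/2)\mu_i(n)$. Put $L=\lceil8/\eta\rceil$.

If $n\ge n_0(\eta)$, normalize using these partitions and run Section 7.1. Everyone receives at least $(1-4/L)\tilde\mu_i\ge(1-\eta)\mu_i(n)$. Each step takes polynomial time:

- The random sets in Lemma 5(a) have at most $m+1$ outcomes.
- Lemma 6 uses at most $\log n$ vertex computations. Their coefficient rows come from the input, so each adds only polynomially many bits to a common denominator.
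- Lemma 8 uses counting and one bipartite matching.
- The zero-sum subfamilies have size bounded in terms of $\eta$, so exhaustive search finds them.

If $n<n_0(\eta)$, ignore agents with zero share. Round each remaining agent's values down to multiples of $\eta\tilde\mu_i/(2m)$, and cap her total at $\tilde\mu_i$. Dynamic programming over the polynomially many utility vectors gives everyone at least $(\alpha-\eta/2)\tilde\mu_i$, and hence at least $(\alpha-\eta)\mu_i(n)$. ∎

## 10. What remains open

The constants are large, so these results do not improve the known ratios for small $n$. They do show that the worst ratio over all $n$ occurs at some finite $n$. This paper does not remove the factor $(\log\log n)^2$, decide whether $d=n+1$ suffices in Theorem 2, or settle the dissertation's remaining mixed case with $m\le n+5$.
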